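\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}

\def\mv{{\mathsf M_v}}
\def\mw{{\mathsf M_w}}
\def\kv{{\mathsf K_v}}
\def\ms{{\mathfrak M}}
\def\ns{{\mathfrak N}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\O{{\mathcal O}}
\def\Q{{\mathcal Q}}
\def\C{{\mathbb C}}
\def\alb{{\mathsf a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{{\mathbf R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Strange duality for bielliptic surfaces]{On the strange duality conjecture for bielliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

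\begin{abstract}
We prove Le Potier's strange duality on every bielliptic surface, for all pairs of orthogonal Mukai vectors of positive square, with respect to the Bridgeland stability conditions attached to the pair. The surface is not assumed generic, the vectors need not be primitive, and the discriminants need not be large. We obtain the three versions of the duality familiar from abelian surfaces, including the asymmetric one between an Albanese fiber and a full moduli space. The duality for Gieseker sheaves follows in an explicit numerical range. The proof uses neither a degeneration nor a Verlinde formula. It rests on a residue identity over a derived Quot scheme, which expresses sections of the theta bundle in terms of determinantal ones.
\end{abstract}
\maketitle

\section{Introduction}

On an irregular surface, Le Potier's strange duality conjecture takes several forms, depending on which continuous invariants of the sheaves are held fixed. Marian and Oprea \cite{MO3} wrote down three of them for abelian surfaces. The same three make sense for bielliptic surfaces, the other irregular minimal surfaces of Kodaira dimension zero. We begin by describing them.

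Let
$$S=(A\times B)/\Gamma$$
be a complex bielliptic surface. Here $A,B$ are elliptic curves, and the finite group $\Gamma$ acts on $A$ by translations and on $B$ with rational quotient. The canonical bundle $K$ is a nontrivial torsion point of the elliptic curve $\widehat S=\Pic^0(S)$. We write $\mathcal P$ for the Poincar\'e bundle on $\widehat S\times\Alb(S)$, and also for its pullback to $\widehat S\times S$. An object $E$ of the derived category has Mukai vector
$$v(E)=(\rk E,\,c_1(E),\,\chi(E))\in\mathbb Z\oplus\text{NS}(S)\oplus\mathbb Z.$$
The Mukai pairing $\langle v(E),v(F)\rangle=-\chi(E,F)$ is symmetric and even, of signature $(2,2)$. We abbreviate $v^2=\langle v,v\rangle$.

Fix two Mukai vectors with
$$v^2>0,\qquad w^2>0,\qquad\langle v,w\rangle=0.$$
They span a positive plane. This plane is also spanned by the real and imaginary parts of $\exp(\beta+i\omega)$, for unique real classes $\beta,\omega$ with $\omega$ ample. Let $\sigma_0$ be the usual Bridgeland stability condition with central charge $Z_0=\langle\exp(\beta+i\omega),\,\cdot\,\rangle$. After changing the sign of $w$ if necessary, we have
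$$Z_0(w)\in i\,\mathbb R_{>0}\cdot Z_0(v).$$
We let $\sigma$ be any rational stability condition sufficiently close to $\sigma_0$ and generic for $v$ and $w$. Generic means that the stable factors of a semistable object have numerically proportional Mukai vectors. If $\sigma_0$ lies on walls, any adjacent chamber is allowed.

Let $\mv$ and $\mw$ be the moduli spaces of $\sigma$-semistable objects, with phases $\phi$ and $\phi'$ such that $\phi'-\phi$ is close to $\frac12$. They are projective by \cite{N}, and we assume throughout that they are nonempty. Inside $\mv$ lie
\begin{itemize}
\item[-] the space $\mathsf M_v^+$ on which $\det E$ is fixed;
\item[-] the space $\mathsf M_v^-$ on which the determinant of the transform $\RHom(E,\mathcal P)$, a line bundle over $\widehat S$, is fixed;
\item[-] the space $\kv$ on which both are fixed.
\end{itemize}
For $E\in\mv$ and $F\in\mw$, the complex $\RHom(E,F)$ lives in degrees $0$ and $1$ and has Euler characteristic zero. Its determinant is a section $\theta$ of a line bundle on $\mv\times\mw$, vanishing on
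$$\{(E,F):\ \Hom(E,F)\neq0\}.$$
The restrictions of this line bundle to the two factors are denoted $\Theta_F\to\mv$ and $\Theta_E\to\mw$. Over each of $\kv\times\mw$ and $\mathsf M_v^\pm\times\mathsf M_w^\pm$ the line bundle splits as an exterior product, which we write $\Theta_w\boxtimes\Theta_v$. The conjecture predicts that $\theta$, when nonzero, makes the two spaces of sections dual.

\vskip.1in

For curves, strange duality was proved by Belkale \cite{Be} and by Marian and Oprea \cite{MO1}. For surfaces, a rank one duality holds in general \cite{MO2}, and cases on rational surfaces were treated in \cite{D}, \cite{Ab}, \cite{BGJ}, among others. The higher rank results for $K3$ surfaces \cite{MO4}, \cite{Ma} and for abelian surfaces \cite{MO5} go through a reduction to rank one on an elliptic surface. The closest to our setting is the work of Bolognese, Marian, Oprea and Yoshioka \cite{BMOY}. They prove the asymmetric duality on a generic polarized abelian surface, when both first Chern classes equal the primitive polarization. Their argument degenerates to a product of elliptic curves, and it relies on a Verlinde formula to match the dimensions of the two sides.

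Neither tool is available here. The N\'eron--Severi group of a bielliptic surface does not grow under specialization, and the dimensions of the spaces of sections are not determined by $v^2$ and $w^2$. Our main result is that the duality nevertheless holds for every surface and every pair.

\begin{theorem}\label{t1}
Let $S$ be any bielliptic surface, and let $v,w$ be orthogonal Mukai vectors of positive square, with $\sigma$ as above. Then $\theta$ induces an isomorphism
$$\mathsf D:H^0(\kv,\Theta_w)^\vee\longrightarrow H^0(\mw,\Theta_v).$$
\end{theorem}

As in \cite{MO1} and \cite{BGJ}, we take an object $V$ of class $v+w$ and consider the Quot scheme of triangles $E\to V\to F$. In those papers one arranges for the Quot scheme to be finite and reduced, and compares the number of its points with a Verlinde number. We do not count points, and we allow the Quot scheme to have any dimension. Instead we prove a residue identity of Cayley--Bacharach type, in the spirit of \cite{GH}. It recovers the value of an arbitrary section of the theta bundle from the determinantal sections attached to the quotients $F$. These quotients can be unstable. A quadratic inequality, valid because of the way $\sigma_0$ is chosen, shows that the theta functions on $\mw$ extend uniquely to them.

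The other two versions follow from Theorem \ref{t1} by a Fourier--Mukai argument.

\begin{theorem}\label{t2}
Under the same assumptions, $\theta$ induces isomorphisms
$$\mathsf D^\pm:H^0(\mathsf M_v^\pm,\Theta_w)^\vee\longrightarrow H^0(\mathsf M_w^\pm,\Theta_v).$$
\end{theorem}

Lastly, we return to sheaves and to the tensor product form of the conjecture.

\begin{theorem}\label{t3}
Let $(S,H)$ be any polarized bielliptic surface, and let $v,w$ be Mukai vectors numerically equal to $(r,dH,\chi)$ and $(r',d'H,\chi')$, with $\chi(v\otimes w)=0$. Assume that $H$ is generic for both, and that
\begin{itemize}
\item[(i)] $r,r'\geq3$ and $d,d'>0$;
\item[(ii)] $\chi,\chi'\leq-3$.
\end{itemize}
Then, on the moduli spaces of Gieseker $H$-semistable sheaves, the determinant of $\mathbf R\Gamma(E\otimes^{\mathbf L}F)$ induces isomorphisms $\mathsf D$, $\mathsf D^+$ and $\mathsf D^-$.
\end{theorem}

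The theorems do not assume that $\theta\neq0$. They show that $\theta$ is nonzero as soon as one of the two spaces of sections is. We do not find a general formula for the common dimension, nor prove that it is always positive; an example is computed at the end of Section \ref{duality}. The argument uses that $\Ext^2(E,E)=0$ for a general $E$, so as written it does not cover abelian surfaces themselves.

\section{The moduli spaces and their determinant line bundles}

\subsection{Notation and preliminaries}
For families $\E,\G$ of perfect complexes on $S$, we set
$$\Delta(\E,\G)=\det\RHom(\E,\G),$$
a line bundle on the base. We extend the notation biadditively, and suppress tensor signs between line bundles. Thus $\Theta_F=\Delta(\E,F)^{-1}$ and $\Theta_E=\Delta(E,\F)^{-1}$, where $\E,\F$ are the universal objects.

The abelian surface $T=A\times\widehat S$ acts on objects by
$$gE=t_x^\star E\otimes y,\qquad g=(x,y),$$
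and it preserves $\sigma$. In particular, so does tensoring by $K$. By Serre duality, two objects in the same heart of $\sigma$ then have no $\Ext^i$ for $i>2$. Hence the derived stack of objects in such a heart is quasi-smooth.

Let $\ms_v$ be the stack of semistable objects; $\mv$ is its good moduli space \cite{AHH}. If $\chi(v,\alpha)=0$, genericity of $\sigma$ implies that the automorphisms of polystable objects act trivially on $\Delta(\E,\alpha)$. Such line bundles therefore descend to $\mv$ \cite{Al}, with the same sections. We call $E$ \emph{good} if it is stable and $\Ext^2(E,E)=0$, and we put
$$n=v^2+1.$$
Estimates like the following are in \cite{N}; we prove the statement we need.

\begin{lemma}\label{geom}
The stack $\ms_v$ coincides with its derived enhancement. It is a reduced local complete intersection of pure dimension $v^2$, and the good objects are dense. The strictly semistable locus has codimension at least $2$ in the $n$-dimensional space $\mv$.
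\end{lemma}

\begin{proof}
The virtual dimension of the stack is $v^2$, and good objects are smooth points. For the first assertions it is enough to show that the remaining objects form a substack of dimension less than $v^2$.

A stable object which is not good satisfies $E\simeq E\otimes K$. By \cite{BrM} it is the pushforward of a simple object $G$ on the canonical cover of $S$, which is an abelian surface. Let $u=v(G)$ and let $\tau$ run over the deck transformations. The Hodge index theorem gives $(u-\tau^\star u)^2\leq0$, so $\langle u,\tau^\star u\rangle\geq u^2$. If $u^2>0$ we get
$$v^2=\sum_\tau\langle u,\tau^\star u\rangle\geq2u^2\geq u^2+2,$$
and $v^2\geq u^2+2$ holds trivially if $u^2\leq 0$. As $G$ depends on $u^2+2$ moduli, these objects form a substack of dimension at most $v^2-1$.

Next consider objects with $s\geq2$ stable factors $E_i$. The classes $v_i$ are proportional, so $\langle v_i,v_j\rangle\geq2$, while $\text{ext}^2(E_j,E_i)\leq1$. Such objects form a substack of dimension at most
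$$\sum_iv_i^2+\sum_{i<j}\left(\langle v_i,v_j\rangle+1\right)\leq v^2-1.$$
Their image in $\mv$ has dimension at most $\sum(v_i^2+1)\leq v^2-2$.
\end{proof}

Let $\omega=\Delta(\E,\E)$, a line bundle on $\ms_v$. Over the stable locus, the pushforward of $\omega$ to $\mv$ is the dualizing sheaf of $\mv$. Since the dualizing sheaf satisfies Serre's condition $S_2$, Lemma \ref{geom} extends this identification to a homomorphism into it over all of $\mv$. We obtain a trace
$$\tr:H^n(\ms_v,\omega)\to\C,$$
which is the usual residue on classes supported at a good point.

\subsection{The Albanese map}
Let $J$ be the subgroup of the Grothendieck group of $S$ consisting of classes with zero Mukai vector. By \cite{BKL}, the group of zero cycles of degree zero is $\Alb(S)$. Therefore
$$J=\widehat S\times\Alb(S),\qquad(y,z)\mapsto[y]-[\O]+z.$$
Let $\Q\to J\times J$ be the line bundle with fibers
$$\Q_{(y,z),(y',z')}=\mathcal P_{y',z}\,\mathcal P_{y,z'}^{-1}.$$
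It identifies $J$ with its dual. After choosing a base point $E_1\in\mv$, we set
$$\alb:\mv\to J,\qquad\alb(E)=[E]-[E_1],$$
and we use the same letter for any family with a base point.

\begin{lemma}\label{poincare}
The map $\alb$ is a morphism, and its two components classify $\det E$ and $\Delta(E,\mathcal P)$. Let $M\subset\mv$ be the connected component of $E_1$, and let $\G$ be a family with base point $G_1$ over a reduced base $Y$. Then, on $M\times Y$,
\begin{equation}\label{seesaw}
\Delta(\E-E_1,\G-G_1)\simeq(\alb\times\alb)^\star\Q.
\end{equation}
In particular, over $M$ we have
\begin{equation}\label{canonical}
\omega\simeq\Delta(\E,E_1)\,\Delta(E_1,\E).
\end{equation}
\end{lemma}

\begin{proof}
By Grothendieck--Riemann--Roch, $\Delta(\O,\mathcal P)$ has degree zero on $\widehat S$. It is thus translation invariant, so $\Delta([y]-[\O],\mathcal P)$ is trivial. If $\alb(E)=(y,z)$, it follows that
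$$\det E\simeq\det E_1\otimes y,\qquad\Delta(E,\mathcal P)\simeq\Delta(E_1,\mathcal P)\otimes\mathcal P_{\cdot,z}.$$
This proves the first statement. Now apply the see-saw theorem to $\det\E$ and to $\Delta(\E,\mathcal P)$. We find $\Delta(\E,\alpha)\simeq\alb^\star\Q_{\cdot,\alpha}$ for $\alpha=[\O_p]-[\O_{p'}]$ and for $\alpha=[y']-[\O]$ respectively. These classes generate $J$, and one more see-saw gives \eqref{seesaw}. For \eqref{canonical}, take $Y=M$ and restrict to the diagonal, along which $\Q$ is trivial.
\end{proof}

Thus $\kv=\alb^{-1}(0)$ consists of the objects with the same class as $E_1$ in the Grothendieck group. The spaces $\mathsf M_v^\pm$ are the preimages of the two factors of $J$.

The group $T$ acts trivially on $J$. Hence
$$\psi_v:T\to J,\qquad\psi_v(g)=[gE]-[E]$$
is a homomorphism which depends only on $v$. \emph{It is an isogeny when $v^2\neq0$.} To check this, write the pullback of $v$ to $A\times B$ as $r+ap_A+bp_B+cp_Ap_B$, with $p_A,p_B$ the point classes of the factors. The component in $H^1(T)\otimes H^{\text{odd}}$ of the Chern character of the family $gE$ is
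$$(a\xi+r\eta)+(c\xi+b\eta)\,p_B.$$
Here $\xi\in H^1(A)\otimes H^1(A)$ and $\eta\in H^1(\widehat S)\otimes H^1(A)$ are nondegenerate tensors, coming from the group law and from $c_1(\mathcal P)$. The two summands give the action on $H^1$ of the two components of $\psi_v$. They are independent because $ab-rc$ is a nonzero multiple of $v^2$.

Consequently the action map
\begin{equation}\label{cover}
\Phi:\kv\times T\to\mv
\end{equation}
is finite \'etale, being the base change of $\psi_v$ along $\alb$. In particular $\kv$ is reduced, and good objects are dense in it.

\section{The residue identity}\label{residue}

\subsection{The statement}
Let $\ms$ be a union of connected components of $\ms_v$. In this section $V$ is any object such that
\begin{equation}\label{amplitude}
\langle v,v(V)\rangle=v^2,\qquad\Ext^i(E',V)=0\ \text{ for all }i\neq0,1\text{ and }E'\in\ms.
\end{equation}
The complex $\mathcal C=\RHom(\E,V)$ is then perfect of amplitude $[0,1]$ and rank $1-n$. Its total space
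$$X=\text{Spec}_{\ms}\Sym\mathcal C^\vee$$
is the derived stack of pairs $(E',\varphi:E'\to V)$. The complement of the zero section
$$\mathsf Q=\{\varphi\neq0\}\subset X$$
is our Quot scheme. Let $\F$ be the cone of the universal map $\E\to V$.

Fix a good object $E\in\ms$, and consider on $X$ the line bundle
$$\Theta_E=\Delta(E,\F)^{-1}=\Delta(E,\E)\,\Delta(E,V)^{-1}.$$
At a point $(E',\varphi)$ with cone $F$, the only possible cohomology of $\RHom(E,F)$ outside degrees $0,1$ is
$$\Ext^{-1}(E,F)=\ker\left(\Hom(E,E')\to\Hom(E,V)\right).$$
Since $E$ is stable, this is nonzero only at the point $o=(E,0)$. Therefore the determinant section $\theta_E$ of $\Theta_E$ is defined on all of $X\setminus\{o\}$, and in particular on $\mathsf Q$.

The local cohomology of $\O_X$ along the zero section, pushed forward to $\ms$, is
$$\det\mathcal C\,[n-1]\otimes\Sym\mathcal C;$$
this is the derived form of Serre's computation for projective bundles, see \cite[Theorem 5.6]{J}. Scalar automorphisms act on $\det\mathcal C$, $\Theta_E$ and $\Sym^k\mathcal C$ with weights $n-1$, $1-n$ and $-k$. After twisting by $\Theta_E$, only the term $k=0$ has cohomology over $\ms$. The boundary map for local cohomology thus takes the form
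$$\partial:H^0(\mathsf Q,\Theta_E)\to H^n(\ms,L_E),\qquad L_E=\Delta(\E,V)\,\Delta(E,\E)\,\Delta(E,V)^{-1}.$$
The fibers of $L_E$ and of $\omega$ at the point $E$ both equal $\Delta(E,E)$. A homomorphism $s:L_E\to\omega$ therefore has a well-defined value $s(E)\in\C$.

\begin{proposition}\label{res}
There is a constant $c\neq0$, independent of $V$ and of the good object $E$, such that for every $s:L_E\to\omega$ we have
$$\tr\,(s\cdot\partial\theta_E)=c\cdot s(E).$$
\end{proposition}

When $\mathsf Q$ is a finite reduced set of triangles $E_i\to V\to F_i$, this is a Lagrange interpolation formula, writing $s(E)$ as a combination of the products $s(E_i)\,\theta(E,F_i)$.

\subsection{Proof of Proposition \ref{res}}
Because $\theta_E$ extends to $X\setminus\{o\}$, the class $\partial\theta_E$ is the image of a local class in
$$H^1_o(X,\Theta_E)=H^n_E(\ms,L_E).$$
We compute the latter by comparison with a universal situation.

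Let $z$ be a column of $N$ variables, and $P$ an $(N-1)\times N$ matrix of variables. Consider the Koszul algebra
$$U=\C[z,P]\otimes\Lambda(\eta_1,\ldots,\eta_{N-1}),\qquad\eta\mapsto Pz.$$
Let $W$ be the perfect $U$-module
$$U\xrightarrow{\ z\ }U^N\xrightarrow{\ P\ }U^{N-1}$$
in degrees $-1,0,1$, where $\eta$ is the null homotopy of the composition. Away from $z=0$ it has amplitude $[0,1]$, and so has a determinant section $t$. We view $t$ as a function, using the standard bases.

\begin{lemma}\label{universal}
The boundary of $t$ in $H^1_{z=0}(U)$ equals
$$c_N\,\frac{\eta_1\cdots\eta_{N-1}}{z_1\cdots z_N}\qquad\text{with }c_N\neq0.$$
\end{lemma}

Granting the lemma, let $R$ be the henselian local ring of $\mv$ at $E$. It is regular, and carries a universal family. Since $E$ is good,
$$\RHom(E,\E)=\left[R\xrightarrow{\ x\ }R^n\right].$$
The linear part of $x$ is the Kodaira--Spencer map. Thus $x_1,\ldots,x_n$ are regular parameters, and the standard generator of the determinant of this complex corresponds at $E$ to $dx_1\wedge\ldots\wedge dx_n$, up to a universal sign. For any $h\geq\hom(E,V)$ we can write
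$$\mathcal C=\left[R^h\xrightarrow{\ \delta\ }R^{N-1}\right],\qquad N=n+h.$$
The reduction $\delta_0$ of $\delta$ at the closed point computes $\RHom(E,V)$. Over $R$, the algebra of functions on $X$ is
$$R[\varphi_1,\ldots,\varphi_h]\otimes\Lambda(\epsilon_1,\ldots,\epsilon_{N-1}),\qquad\epsilon\mapsto\delta\varphi.$$

Represent the composition
$$\RHom(E,\E)\otimes_R\mathcal C\to\RHom(E,V)\otimes R$$
by a chain map. It has three components
$$\mu_0:R^h\to R^h,\qquad\mu_1:R^{N-1}\to R^{N-1},\qquad\nu:R^n\otimes R^h\to R^{N-1},$$
subject to
\begin{equation}\label{chain}
\delta_0\mu_0\varphi-\nu(x\otimes\varphi)=\mu_1\delta\varphi.
\end{equation}
At the closed point, $(\mu_0,\mu_1)$ represents composition with the identity of $E$. After a homotopy we may assume that $\mu_0$ and $\mu_1$ reduce to identity matrices. By \eqref{chain}, the substitution
$$z=(x,\ \mu_0\varphi),\qquad P=\left(-\nu(\,\cdot\otimes\varphi),\ \delta_0\right),\qquad\eta=\mu_1\epsilon$$
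is a homomorphism of differential graded algebras from $U$ to the functions on $X$. It pulls back $W$ to the cone of $\RHom(E,\E)\to\RHom(E,V)$, that is, to $\RHom(E,\F)$. It therefore pulls back $t$ to $\theta_E$. The preimage of $\{z=0\}$ is $o$.

By Lemma \ref{universal}, the local class of $\theta_E$ is
$$c_N\cdot\frac1{x_1\cdots x_n}\cdot\frac{\epsilon_1\cdots\epsilon_{N-1}}{\varphi_1\cdots\varphi_h}$$
times the standard generator of $\Theta_E$. A factor $\det\mu_1/\det\mu_0$ has been dropped, since it equals $1$ at the closed point and the class is killed by the maximal ideal. The last fraction is the standard generator of $\det\mathcal C$. Multiplying by the generator of $\Theta_E$ gives a generator of $L_E$ whose value at $E$ is $\pm dx_1\wedge\ldots\wedge dx_n$. Applying $s$ and taking the residue, we obtain $\pm c_N\,s(E)$, with a sign depending only on $n$ and $h$. Any two pairs $(E,V)$ can be treated with the same $h$, so the constant is the same for both.\qed

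\vskip.1in
\noindent{\it Proof of Lemma \ref{universal}.}
The locus $Pz=0$ has codimension $N-1$, so $U$ resolves the ring $\C[z,P]/(Pz)$. Where $z_i\neq0$, we have $t=\pm P_i/z_i$, with $P_i$ the maximal minor omitting the $i$th column. Hence $t$ is nonzero and has bidegree $(-1,N-1)$ in $(z,P)$. Being of negative degree in $z$, it does not extend across $z=0$, so its boundary is nonzero.

The local cohomology of $U$ is computed by the complex
$$H^N_{z=0}(\C[z,P])[-N]\otimes\Lambda(\eta),$$
where each $\eta_j$ has bidegree $(1,1)$. The terms of cohomological degree $1$ are multiples of $\eta_1\cdots\eta_{N-1}$. Up to scale, the only one of bidegree $(-1,N-1)$ is the one in the statement.\qed

\subsection{Connectedness}
Our first use of the identity is a variant of Mukai's connectedness argument for $K3$ surfaces, cf.\ \cite{KLS}, with a residue in place of a Chern class.

\begin{lemma}\label{connected}
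The space $\mv$ is connected.
\end{lemma}

\begin{proof}
Let $\ms$ be one connected component, with a good object $E$, and suppose that $V$ is a stable object in another. Moving $V$ by $T$, we arrange that $[V]=[E]$. The component $\ms$ is preserved by tensoring with $K$, since $T$ is connected. Hence $\Hom(E',V)=\Ext^2(E',V)=0$ for all $E'\in\ms$. This means that \eqref{amplitude} holds and that $\mathsf Q$ is empty. By \eqref{canonical} there is an isomorphism $s:L_E\to\omega$. Proposition \ref{res} gives $s(E)=0$, a contradiction.
\end{proof}

We may now apply \eqref{seesaw} to the whole product $\mv\times\mw$, with base points $E_1,F_1$:
\begin{equation}\label{split}
\Delta(\E,\F)^{-1}\simeq\left(\Theta_{F_1}\boxtimes\Theta_{E_1}\right)\otimes(\alb\times\alb)^\star\Q^{-1}.
\end{equation}
The isomorphism is unique up to a scalar. The last factor is trivial over $\kv\times\mw$ and over $\mathsf M_v^\pm\times\mathsf M_w^\pm$. This defines the maps $\mathsf D$ and $\mathsf D^\pm$ of the introduction.

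\section{Theta functions extend to the unstable quotients}\label{extend}

Proposition \ref{res} involves sections over $\mathsf Q$, while the duality concerns sections over $\mw$. We connect the two through a stack containing both $\ms_w$ and all the cones.

Let $Z$ be the central charge of $\sigma$, and define real linear forms $\mathsf x,\mathsf y$ by
$$Z(b)=\mathsf x(b)\,Z(v)+\mathsf y(b)\,Z(w).$$
Let $\mathcal A$ be the heart of objects with phases in $(\phi,\phi+1]$. We have $\mathsf y\geq0$ on $\mathcal A$. A semistable object with phase in $[\phi,\phi+1]$ has $\mathsf x>0$ exactly when its phase is less than $\phi'$. Define the derived stack
$$\ns=\left\{F\in\mathcal A:\ v(F)=w,\ \ \mathsf x(G)<1\text{ for every quotient }F\to G\text{ in }\mathcal A\right\}.$$
The condition bounds the Harder--Narasimhan polygon from above, so it is open. Clearly $\ms_w\subset\ns$.

For a stable $E\in\mv$, the section $\theta_E$ is defined on $\ns$. Indeed $\Ext^2(E,F)=0$ by comparison of phases. A nonzero element of $\Ext^{-1}(E,F)$ would embed $E[1]$ in $F$, and the quotient would have $\mathsf x=1$.

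\begin{proposition}\label{ext}
\begin{itemize}
\item[(i)] Assume that $V$ has class $v+w$ and that all its Harder--Narasimhan phases lie in $(\phi,\phi')$. Then \eqref{amplitude} holds, and taking cones defines a morphism $\mathsf Q\to\ns$.
\item[(ii)] For $E\in\mv$, the restriction $H^0(\ns,\Theta_E)\to H^0(\mw,\Theta_E)$ is an isomorphism.
\end{itemize}
\end{proposition}

\begin{proof}
The vanishing in \eqref{amplitude} follows from the phases and Serre duality. The cone $F$ of a nonzero $\varphi:E'\to V$ is an extension of $E'[1]$ by $V$, so it lies in $\mathcal A$. Let $G=F/F'$ be a quotient, and let $V'$ be the fiber of $V\to G$. The triangles
$$G[-1]\to V'\to V,\qquad E'\to V'\to F'$$
show that the phases of $V'$ lie in $[\phi,\phi')$. Moreover $V'\neq0$, because $\varphi$ factors through it. Thus $1-\mathsf x(G)=\mathsf x(V')>0$, which proves (i).

For (ii) we use the derived form of Teleman's quantization theorem \cite{T}, due to Halpern-Leistner:
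\begin{itemize}
\item[] Let $\mathfrak S$ be a closed $\Theta$-stratum in a quasi-smooth derived stack $\mathfrak X$ with affine diagonal. Orient the $\mathbb G_m$-action at its center so that the virtual normal complex $\mathcal N$ has negative weights. If $\Lambda$ is a line bundle such that $\Lambda\otimes\det\mathcal N$ has negative weight along the center, then $\mathbf R\Gamma(\mathfrak X,\Lambda)=\mathbf R\Gamma(\mathfrak X\setminus\mathfrak S,\Lambda)$.
\end{itemize}
This is \cite[Proposition 2.1.3]{HL2}. There the hypothesis is that the $!$-restriction of $\Lambda$ to $\mathfrak S$ has negative weights. As $\mathfrak S$ and $\mathfrak X$ are both quasi-smooth, that restriction is a shift of $\Lambda\otimes\det\mathcal N$.

The numerical input is the following.

\begin{lemma}\label{inequality}
Only finitely many Harder--Narasimhan types occur in $\ns$. If $\sigma$ is close enough to $\sigma_0$, and $b$ is the class of the quotient of some $F\in\ns$ by a proper nonzero step of its Harder--Narasimhan filtration, then
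$$\langle v+w-b,\,b\rangle>0.$$
\end{lemma}

The Harder--Narasimhan strata form a $\Theta$-stratification of $\ns$; see \cite{HL1}, \cite{AHH}. Consider a stratum with factors of classes $w_1,\ldots,w_s$ in order of decreasing phase, on which $\mathbb G_m$ acts with weights $\lambda_1>\ldots>\lambda_s$. Put $b_k=w_{k+1}+\ldots+w_s$. At a point $\bigoplus F_i$ of the center,
$$\mathcal N=\bigoplus_{i<j}\RHom(F_i,F_j)[1].$$
Using $\langle v,w\rangle=0$, we compute
\begin{align*}
\text{wt}\,(\det\mathcal N)&=-\sum_{i<j}(\lambda_i-\lambda_j)\langle w_i,w_j\rangle=-\sum_{k<s}(\lambda_k-\lambda_{k+1})\langle w-b_k,b_k\rangle,\\
\text{wt}\,(\Theta_E)&=\sum_i\lambda_i\langle v,w_i\rangle=-\sum_{k<s}(\lambda_k-\lambda_{k+1})\langle v,b_k\rangle.
\end{align*}
By Lemma \ref{inequality} the sum is negative. Removing the unstable strata one at a time therefore does not change the sections of $\Theta_E$. What remains is the derived stack of semistable objects, which equals $\ms_w$ by Lemma \ref{geom}.
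\end{proof}

\noindent{\it Proof of Lemma \ref{inequality}.}
The factors with $\mathsf x>0$ make up a quotient of $F$, and $\mathsf x(w)=0$. Hence
$$\sum|\mathsf x(w_i)|<2,\qquad\sum|\mathsf y(w_i)|=1.$$
So $\sum|Z(w_i)|$ is bounded. By the support property, the types $(w_i)$ lie in a finite set, which can be chosen independently of $\sigma$ in a small neighborhood of $\sigma_0$.

A class $b$ as in the statement satisfies $0<\mathsf x(b)<1$ and $0\leq\mathsf y(b)\leq1$. Write numerically
$$b=x_0v+y_0w+b^\perp,$$
with $b^\perp$ in the orthogonal complement of $v$ and $w$, which is negative definite. Since $Z_0(b^\perp)=0$, the numbers $x_0,y_0$ are the limits of $\mathsf x(b),\mathsf y(b)$ as $\sigma\to\sigma_0$. There are finitely many $b$, so for $\sigma$ close to $\sigma_0$ we have $0\leq x_0,y_0\leq1$. Then
$$\langle v+w-b,b\rangle=x_0(1-x_0)\,v^2+y_0(1-y_0)\,w^2-(b^\perp)^2\geq0.$$
Equality forces $b$ to be numerically one of $0,v,w,v+w$. This contradicts $0<\mathsf x(b)<1$.\qed

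\section{Strange duality}\label{duality}

\subsection{The Verlinde bundles}
As in \cite{Po} and \cite{O}, we push the theta bundles forward to $J$:
$$\mathbb V=\alb_\star\Theta_{F_1},\qquad\mathbb W=\alb_\star\Theta_{E_1}.$$
Let $\mathcal L\to T$ be the line bundle with fibers $\Delta(gE_1,F_1)^{-1}=\Delta(E_1,g^{-1}F_1)^{-1}$. We claim that
\begin{equation}\label{ample}
\mathcal L\text{ is ample},\qquad\chi(\mathcal L)^2=\deg\psi_v\cdot\deg\psi_w.
\end{equation}
Indeed, \eqref{seesaw} shows that
$$t_h^\star\mathcal L\otimes\mathcal L^{-1}\simeq\psi_v^\star\,\Q_{\cdot,\psi_w(h)}.$$
The Mumford homomorphism of $\mathcal L$ is thus an isogeny of degree $\deg\psi_v\cdot\deg\psi_w$. By our choice of $\sigma_0$ and of the sign of $w$, the class of $\Theta_{F_1}$ is a positive multiple of the divisor class that Bayer and Macr\`i attach to $\sigma_0$. That class is nef on every family of $\sigma_0$-semistable objects \cite{BM1}. So $\mathcal L$ is nef and nondegenerate, hence ample.

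By \eqref{seesaw} again, the cover \eqref{cover} satisfies $\Phi^\star\Theta_{F_1}\simeq\Theta_w\boxtimes\mathcal L$, and similarly for $\mw$. Therefore
\begin{equation}\label{pullback}
\psi_v^\star\mathbb V\simeq H^0(\kv,\Theta_w)\otimes\mathcal L,\qquad\psi_w^\star\mathbb W\simeq H^0(\mathsf K_w,\Theta_v)\otimes(-1)^\star\mathcal L.
\end{equation}
It follows that $\mathbb V$ and $\mathbb W$ are locally free, that their formation commutes with base change, and that their twists by $\Pic^0(J)$ have no higher cohomology. With $\rho=\chi(\mathcal L)/\deg\psi_w$, equation \eqref{ample} gives
\begin{equation}\label{ratio}
h^0(\mw,\Theta_{E_1})=\rho\cdot\rk\mathbb W,\qquad h^0(\mv,\Theta_{F_1})=\rho^{-1}\cdot\rk\mathbb V.
\end{equation}

\subsection{Proof of Theorem \ref{t1}}
The main step is

\begin{proposition}\label{span}
The transpose $\mathsf D^\vee:H^0(\mw,\Theta_v)^\vee\to H^0(\kv,\Theta_w)$ is surjective.
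\end{proposition}

The theorem follows quickly. The proposition and \eqref{ratio} give $\rk\mathbb V\leq\rho\cdot\rk\mathbb W$. The pair $(w,-v)$ satisfies the same assumptions as $(v,w)$, with the same $\sigma$. Serre duality
$$\RHom(F,E\otimes K[1])=\RHom(E,F)^\vee[-1]$$
matches the theta bundles of the two pairs. The proposition for $(w,-v)$ thus gives $\rk\mathbb W\leq\rho^{-1}\cdot\rk\mathbb V$. Both inequalities must be equalities, and $\mathsf D^\vee$ is a surjection between spaces of equal dimension.\qed

\subsection{Proof of Proposition \ref{span}}

\subsubsection{The choice of $V$}
The map $\mathsf D$ does not depend on the base points $E_1\in\kv$ and $F_1\in\mw$. Take $E_1$ good, and let $F\in\mw$ be stable. By \eqref{ample}, $\theta(E_1,gF)$ is a section of an ample line bundle on $T$, so it vanishes at some $g$. Setting $F_1=gF\otimes K^{-1}$, we have $\Ext^1(F_1,E_1)\neq0$ by Serre duality. Choose a nonsplit triangle
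$$E_1\to V\to F_1.$$
The phases of $V$ lie in $[\phi,\phi']$. A stable quotient of phase $\phi$, or a stable subobject of phase $\phi'$, would split the triangle. So Proposition \ref{ext} applies to $V$, and to all the objects $gV$ with $g\in T$.

\subsubsection{Comparing determinant lines}
Let $E\in\kv$. Since $[E]=[E_1]$, we may join $E$ to $E_1$ by a path in the $K$-theory space of $S$. The determinant is a map from $K$-theory to graded lines, also over derived bases \cite{STV}. The path therefore gives isomorphisms
$$\kappa_E(\G):\Delta(E,\G)\to\Delta(E_1,\G)$$
for all families $\G$. They commute with base change and are multiplicative in triangles. No signs arise below, since all the complexes involved have even rank. We regard $\kappa_E(\G)$ as a nowhere vanishing section of $\Delta(E_1-E,\G)$.

The path was chosen separately for each $E$, but certain ratios vary algebraically. Suppose the base $Y$ of $\G$ is proper, connected and reduced. Over $\kv\times Y$, the isomorphism \eqref{seesaw} trivializes $\Delta(E_1-\E,\G-G_1)$. As $\mv$ is connected, we can scale \eqref{seesaw} so that this trivialization is the tautological one along $\kv\times\{G_1\}$. Then
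\begin{equation}\label{compare}
\text{its restriction to }\{E\}\times Y\text{ equals }\ \kappa_E(\G)/\kappa_E(G_1),
\end{equation}
since both are trivializations over $Y$ and they agree at $G_1$. Taking $Y=\mw$, we find that for every functional $\lambda$ on $H^0(\mw,\Theta_{E_1})$,
\begin{equation}\label{transpose}
\mathsf D^\vee(\lambda)|_E=\kappa_E(F_1)\cdot\lambda\left(\kappa_E(\F)^{-1}\theta_E\right).
\end{equation}
Here the constant line $\Delta(E_1,F_1)$ has been trivialized once and for all.

\subsubsection{Constructing functionals}
Let $L_{E,g}$ be the line bundle $L_E$ of Section \ref{residue} formed with the object $gV$, and set
$$N_g=L_{E_1,g}^{-1}\,\omega.$$
By \eqref{canonical} and \eqref{seesaw},
\begin{equation}\label{twists}
N_0\simeq\Theta_{F_1},\qquad N_g=N_0\,\Delta(\E-E_1,gV-V)^{-1}\simeq N_0\otimes\alb^\star\Q^{-1}_{\cdot,\psi_{v+w}(g)}.
\end{equation}
A section $s\in H^0(\mv,N_g)$ defines a functional on $H^0(\mw,\Theta_{E_1})$ as follows. Given a section $t$, extend it to $\ns$ by Proposition \ref{ext}, pull it back to the Quot scheme of $gV$, and put
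$$\lambda_s(t)=\tr\,(s\cdot\partial t).$$

Let $E\in\kv$ be good. The section $\kappa_E(\F)^{-1}\theta_E$ is already defined on $\ns$, so it is its own extension. On the Quot scheme, the triangle $\E\to gV\to\F$ gives
$$\kappa_E(\F)^{-1}=\kappa_E(\E)/\kappa_E(gV).$$
The right side is pulled back from $\ms_v$. It thus commutes with $\partial$, and defines an isomorphism $L_{E,g}\to L_{E_1,g}$. Compose it with $s$ and apply Proposition \ref{res}:
$$\lambda_s\left(\kappa_E(\F)^{-1}\theta_E\right)=c\cdot s|_E\cdot\frac{\kappa_E(E)}{\kappa_E(gV)}.$$
Since $\kappa_E(V)=\kappa_E(E_1)\kappa_E(F_1)$, equation \eqref{transpose} becomes
$$\mathsf D^\vee(\lambda_s)|_E=c\cdot s|_E\cdot\frac{\kappa_E(V)}{\kappa_E(gV)}\cdot\frac{\kappa_E(E)}{\kappa_E(E_1)}.$$
We read both fractions through \eqref{compare}. With $Y=T$, the first is the identification of $N_g$ with $N_0$ over $\kv$ given by \eqref{twists}. With $Y=\mv$, the second is the restriction to the diagonal of an algebraic trivialization over $\kv\times\mv$. It gives an isomorphism $\iota:N_0|_{\kv}\to\Theta_w$ independent of $g$ and $s$. Good objects are dense in the reduced space $\kv$, so
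$$\mathsf D^\vee(\lambda_s)=c\cdot\iota\left(s|_{\kv}\right).$$

\subsubsection{Varying $g$}
It remains to see that the restrictions $s|_{\kv}$ span $H^0(\kv,N_0)$. The map $\psi_{v+w}$ is surjective, because $(v+w)^2>0$. By \eqref{twists}, we are therefore asking that the evaluation map at the origin
$$\bigoplus_{P\in\Pic^0(J)}H^0(J,\mathbb V\otimes P)\to\mathbb V|_0$$
be surjective. This holds for any vector bundle on an abelian variety whose twists by $\Pic^0$ have no higher cohomology \cite[Proposition 2.13]{PP}.\qed

\subsection{Proof of Theorem \ref{t2}}
Let $p_1,p_2$ be the projections of $J\times J$. By \eqref{split}, $\theta$ defines a morphism
$$\mathbb V^\vee\to{p_1}_\star\left(p_2^\star\mathbb W\otimes\Q^{-1}\right).$$
The higher direct images vanish. Over each point of $J$, this morphism is the map $\mathsf D$ for the corresponding fiber of $\alb$. By Theorem \ref{t1} it is an isomorphism.

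Let $C$ be either factor of $J$. Multiplication by $\theta$, followed by restriction, gives
$$H^1(C,\mathbb V^\vee)\to H^1(C\times J,\,p_2^\star\mathbb W\otimes\Q^{-1})\to H^1(C\times C,\,p_2^\star\mathbb W).$$
We have just seen that the first arrow is an isomorphism. By \eqref{pullback}, $H^1(C,\mathbb W)=0$, so the last group is $H^1(C,\O)\otimes H^0(C,\mathbb W)$. Over $C\times J$, the bundle $\Q^{-1}$ is pulled back from a Poincar\'e bundle on $C\times(J/C)$. Its only direct image under $p_2$ is $H^1(C,\O)\otimes\O_C$, in degree $1$, the identification being given by restriction to $C\times C$. Hence the second arrow is an isomorphism too. Under Serre duality on $C$, the composition is the map
$$H^0(C,\mathbb V)^\vee\to H^0(C,\mathbb W)$$
defined by $\theta|_{C\times C}$. This is $\mathsf D^+$ or $\mathsf D^-$, according to the choice of $C$.\qed

\begin{remark}
Let $L$ be ample with $\chi(L)=\ell$, and take $v=(1,0,-k)$ and $w=(0,L,0)$. On one side of $\sigma_0$, the space $\mathsf M_v^+$ is the Hilbert scheme $S^{[k]}$, and $\Theta_w$ is induced by $L$ from the symmetric product. Let $f$ be a fiber of $S\to\Alb(S)$. The spaces $H^0(L\otimes y)$ form a bundle $\widehat L\to\widehat S$ of rank $\ell$ and degree $-L\cdot f$. The Fourier--Mukai transform of $\mathbb V|_{\Alb(S)}$ is $\Sym^k\widehat L$. Therefore
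$$h^0(\kv,\Theta_w)=-\deg\Sym^k\widehat L=(L\cdot f)\binom{k+\ell-1}{\ell}.$$
Unlike the Verlinde numbers of abelian surfaces, this is not a function of $v^2=2k$ and $w^2=2\ell$.
\end{remark}

\section{Variation of stability and Gieseker sheaves}

We now prove Theorem \ref{t3}. Since
$$\mathbf R\Gamma(E\otimes^{\mathbf L}F)=\RHom(E^\vee,F)$$
for the derived dual $E^\vee$, we apply Theorems \ref{t1} and \ref{t2} to the pair
$$v^\vee=(r,-dH,\chi),\qquad w=(r',d'H,\chi').$$
Both squares are positive. We show that the resulting moduli stacks agree with the Gieseker stacks in codimension $1$.

Write $H^2=2m$, and let $\sigma_{s,t}$ be the stability condition with central charge
$$Z_{s,t}=\langle\exp((s+it)H),\,\cdot\,\rangle.$$
The plane of $v^\vee$ and $w$ lies in the span of $1$, $H$ and the point class, so $\sigma_0=\sigma_{s,t_0}$ for some $s$ and $t_0$. On this plane, $Z_0$ sends a class of rank $p$ and first Chern class $qH$ to $2mt_0\,(t_0p+i(q-sp))$. The values at $v^\vee$ and $w$ are orthogonal and have positive real parts. It follows that
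$$-\frac dr<s<\frac{d'}{r'},$$
and that $w$ has the sign required in the introduction.

For $t\gg0$, the $\sigma_{s,t}$-semistable objects of class $w$ are the Gieseker semistable sheaves \cite[Section 14]{Br}, \cite{N}. Derived duality exchanges $\sigma_{s,t}$ and $\sigma_{-s,t}$, cf.\ \cite{BM2}, so those of class $v^\vee$ are the duals of Gieseker semistable sheaves of class $v$. The same symmetry allows us to treat only $w$ below. The next lemma is modeled on the Hodge index argument used in \cite{BMOY} to show that theta bundles are movable.

\begin{lemma}\label{walls}
Let $t\geq t_0$, and let $u$ be a numerically nonzero isotropic class with $Z_{s,t}(u)\in\mathbb R\cdot Z_{s,t}(w)$. Then $|\langle u,w\rangle|\geq4$.
\end{lemma}

Assuming the lemma, perturb the segment from $\sigma_0$ to the Gieseker chamber so that it starts at $\sigma$ and crosses walls at general points. By local finiteness, we may assume that each wall crossed meets the original segment.

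Consider objects which are semistable on one side of such a wall and unstable on the other. Their Harder--Narasimhan factors have classes $w_1,\ldots,w_k$, with $k\geq2$, in the closed positive cone of a hyperbolic lattice of rank $2$. Set $\ell_i=0$ if $w_i^2>0$. Otherwise write $w_i=\ell_iu_i$ numerically, with $u_i$ primitive and isotropic. For generic stability conditions,
$$\dim\ms_{w_i}\leq w_i^2+\ell_i.$$
This is Lemma \ref{geom} in the first case, and is proved in \cite{N} in the second. There is no $\Ext^2$ from a factor to one of higher phase. The objects in question therefore form a substack of dimension at most $\sum\dim\ms_{w_i}+\sum_{i<j}\langle w_i,w_j\rangle$, hence of codimension at least
$$\sum_{i=1}^k\left(\tfrac12\langle w_i,w-w_i\rangle-\ell_i\right).$$
Each summand is at least $1$:
\begin{itemize}
\item[-] if $w_i$ is isotropic, the summand is $\ell_i(\frac12\langle u_i,w\rangle-1)$, and Lemma \ref{walls} applies;
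\item[-] if $w-w_i$ is isotropic but $w_i$ is not, then $\langle w_i,w-w_i\rangle=\langle w,w-w_i\rangle\geq4$;
\item[-] if neither is isotropic, then $\langle w_i,w-w_i\rangle^2\geq w_i^2\,(w-w_i)^2\geq4$.
\end{itemize}

Thus the stack for $\sigma$ and the Gieseker stack share an open substack whose complement has codimension at least $2$ in each. This open substack is $T$-invariant. Since $T$ acts transitively on $J$, the same statement holds after fixing either or both determinants. All these stacks are local complete intersections, so the theta bundles have the same sections in the two models. The duality maps agree as well, and Theorem \ref{t3} follows.\qed

\vskip.1in
\noindent{\it Proof of Lemma \ref{walls}.}
Let $\xi_t$ be the vector of rank $1$ orthogonal to $w$ in the plane spanned by the real and imaginary parts of $\exp((s+it)H)$. The hypothesis says that $\langle u,\xi_t\rangle=0$. Write $\xi_t=(1,-\delta H,-\gamma)$. Then
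$$\delta=-s+\frac{\text{Re}\,Z_{s,t}(w)}{2m(d'-r's)},\qquad2m\delta d'=|\chi'|+r'\gamma.$$
The first formula shows that $\delta$ increases with $t$, and the second that $\gamma$ does too. At $t=t_0$ we have $\xi_t=v^\vee/r$. Hence $\delta,\gamma>0$ for all $t\geq t_0$.

Let $u=(p,\eta,q)$ and $e=H\cdot\eta$. Changing the sign of $u$, we assume $e\geq0$. Orthogonality to $\xi_t$ and the Hodge index theorem give
$$\delta e=p\gamma-q,\qquad4mpq=2m\eta^2\leq e^2.$$
We must bound from below the integer
$$\langle u,w\rangle=d'e+p|\chi'|-qr'.$$
\begin{itemize}
\item[(a)] Suppose $pq\leq0$. If $p\leq0\leq q$, then $p=q=e=0$, and the Hodge index theorem makes $u$ numerically zero. So $p\geq0\geq q$, not both zero. Then $e\geq1$ and $\langle u,w\rangle\geq1+3$.
\item[(b)] Suppose $p,q>0$. Then $0<\delta e<p\gamma$, so $4m\delta q<e\gamma$. As $r'\gamma<2m\delta d'$, we get $qr'<d'e/2$. Thus $\langle u,w\rangle>p|\chi'|\geq3$.
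\item[(c)] Suppose $p,q<0$. Then $0<\delta e<|q|$, so $4m\delta|p|<e$. As $|\chi'|<2m\delta d'$, we get $|p\chi'|<d'e/2$. Thus $\langle u,w\rangle>|q|r'\geq3$.\qed
\end{itemize}

\end{document}
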